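\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Unramified $\PSL_2(\FF_q)$-covers of surfaces in every genus at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finite group $G$, the topological types of unramified $G$-covers of a closed surface of genus $g$ are the orbits of the mapping class group on the epimorphisms from the surface group onto $G$. Dunfield and Thurston showed that these orbits are classified by $H_2(G,\ZZ)$ once $g$ is large in terms of $G$. For simple groups and a fixed genus, the same classification is the surface analogue of Wiegold's conjecture.

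We prove it for $G=\PSL_2(\FF_q)$, for every $g\geq3$ and every power $q$ of a prime $p\geq17$. There are exactly two orbits, so the moduli space of curves of genus $g$ with a $G$-structure has exactly two components. The main step is arithmetic: for $\kappa\neq0,4$, every orbit on the Markoff surface $x^2+y^2+z^2=xyz+\kappa$ over $\overline{\FF}_p$ contains a point with a zero coordinate.
\end{abstract}

\maketitle

\section{Introduction}

The topological classification of finite group actions on surfaces goes back to Nielsen \cite{Nielsen}. Let $\Sigma_g$ be a closed oriented surface of genus $g$, with fundamental group
\[
\pi_g=\langle\alpha_1,\beta_1,\dots,\alpha_g,\beta_g\mid[\alpha_1,\beta_1]\cdots[\alpha_g,\beta_g]=1\rangle .
\]
For a finite group $G$, let $E_g(G)$ be the set of epimorphisms $\pi_g\to G$ up to conjugation in $G$. The orbits of the mapping class group $\Mod_g$ on $E_g(G)$ are the topological types of free $G$-actions with quotient $\Sigma_g$. They are also the connected components of the moduli space $M_g(G)$ of complex curves with a $G$-structure, introduced by Deligne and Mumford \cite{DM}.

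The image of the fundamental class in $H_2(G,\ZZ)$ is constant on each orbit. It is a complete invariant for cyclic groups by Nielsen \cite{Nielsen}, and for abelian groups by Edmonds \cite{Edmonds}. Livingston \cite{Livingston} proved that it is always complete after stabilization. Dunfield and Thurston \cite{DT} proved that it is complete for $g\geq g_0(G)$.

Much less is known when the genus is fixed and the group varies. For simple groups, the assertion that the homology class is a complete invariant is the surface analogue of Wiegold's conjecture on generating tuples; see Lubotzky's survey \cite{Lubotzky}. It has to be decided family by family, since Funar and Lochak \cite{FL} found simple characteristic quotients of surface groups. The first family to consider is $\PSL_2(\FF_q)$. For free groups, Gilman \cite{Gilman} treated $\PSL_2(\FF_p)$ in rank at least three, and Garion \cite{Garion} treated $\PSL_2(\FF_q)$ in rank at least four.

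Recent progress for surfaces concerns the once-punctured torus, where the expected answer was formulated by McCullough and Wanderley \cite{MW}. Following Bourgain, Gamburd, and Sarnak \cite{BGS} and Chen \cite{Chen24}, their conjecture was proved by Martin \cite{Martin2} for primes with $24504480\nmid p^2-1$, and by Kingsbury-Neuschotz \cite{KN} and Chen \cite{Chen26} for all large primes. Jabara \cite{Jabara} settled the case of commutator trace $-2$ for every prime $p\geq5$. These theorems are all about prime fields.

We solve the problem for closed surfaces of genus at least three, over every finite field of characteristic at least $17$. Given $\rho\colon\pi_g\to\PSL_2(\FF_q)$, lift the images of the generators to matrices $A_j,B_j\in\SL_2(\FF_q)$ and put
\[
\varepsilon(\rho)\coloneqq[A_1,B_1]\cdots[A_g,B_g]\in\{\pm1\}.
\]
This sign is the homology class of $\rho$.

\begin{theorem}\label{thm:main}
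Let $q$ be a power of a prime $p\geq17$, and let $g\geq3$. Then $\Mod_g$ has exactly two orbits on $E_g(\PSL_2(\FF_q))$, and they are distinguished by $\varepsilon$. Equivalently, $M_g(\PSL_2(\FF_q))$ has exactly two connected components.
\end{theorem}

The proof gives a normal form in each orbit, which has the following consequence.

\begin{corollary}\label{cor:SL}
For the same $q$ and $g$, the group $\Mod_g$ acts transitively on $E_g(\SL_2(\FF_q))$. Every epimorphism $\pi_g\to\SL_2(\FF_q)$ factors through the fundamental group of a handlebody bounded by $\Sigma_g$. In particular, if $q=p$, then it lifts to $\SL_2(\ZZ)$.
\end{corollary}

We do not classify the orbits in genus two or in characteristic less than $17$.

\medskip

These results rest on a property of the \emph{generalized Markoff surface}
\[
X_\kappa\colon\quad x^2+y^2+z^2=xyz+\kappa .
\]
Let $\Gamma$ be the group generated by the Vieta involution $(x,y,z)\mapsto(yz-x,y,z)$, the permutations of the coordinates, and the changes of two signs. Slightly extending the terminology of Ma, Yang, and Yang \cite{MYY}, we call a point with a zero coordinate a \emph{cusp}.

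\begin{theorem}\label{thm:cusp}
Let $p\geq17$ be a prime and let $\kappa\in\overline{\FF}_p\setminus\{0,4\}$. Then every $\Gamma$-orbit in $X_\kappa(\overline{\FF}_p)$ contains a cusp.
\end{theorem}

Two comments are in order. First, for points over $\FF_p$ with $p$ large, Theorem~\ref{thm:cusp} follows from \cite{Chen26,KN}. Our proof does not use those papers and places no restriction on the field of definition. Second, both excluded values of $\kappa$ are true exceptions. The orbit of $(2,2,2)$ on $X_4$ has no cusp, and neither does the orbit of $(3,3,3)$ on $X_0$ when $p\equiv3\pmod4$.

\medskip

The proof of Theorem~\ref{thm:cusp} combines flows on the Markoff graph with the Galois action on covers. Rational flows appear in Bowditch's work on McShane's identity \cite{Bowditch} and in Martin's proof of Chen's congruence \cite{Martin1}. The technique of testing a cusp-free set against such flows is used in \cite{MYY}. We attach a flow to the orbit itself, and compare its expansion at infinity with a constraint coming from Jacobi sums. Subsection~\ref{sub:overview} outlines this argument. A cusp is a simple closed curve whose image is an involution, and enough such curves let us split a cover into pieces of genus one.

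Section~\ref{sec:flows} constructs and expands the flow. Section~\ref{sec:cusps} proves Theorem~\ref{thm:cusp}. Section~\ref{sec:split} splits the surface, and Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:SL}. Throughout, $p\geq17$ is a prime, $K=\overline{\FF}_p$, and $i\in K$ is a square root of $-1$.

\section{The flow of an orbit}\label{sec:flows}

Fix $\kappa\in K\setminus\{0,4\}$. A \emph{weight} is a finitely supported $\Gamma$-invariant function $f\colon X_\kappa(K)\to K$. Every orbit is finite, so its indicator function is a weight. Put
\[
\Delta_x\coloneqq2x-yz,\qquad\Delta_y\coloneqq2y-xz,\qquad\Delta_z\coloneqq2z-xy.
\]
The Vieta involution in $x$ changes the sign of $\Delta_x$, and $\Delta_x^2=y^2z^2-4y^2-4z^2+4\kappa$. For a weight $f$, the function
\[
\nu(y,z)\coloneqq\sum_{P}\frac{f(P)}{(y-y_P)(z-z_P)}
\]
is symmetric, and odd in each variable. Define a rational function and a rational $1$-form on $X_\kappa$ by
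\[
\Phi_x\coloneqq\Delta_x\,\nu(y,z),\qquad
\omega_x\coloneqq\frac1{\Delta_x}\left(\frac{y\,dz}{\kappa-z^2}+\frac{z\,dy}{\kappa-y^2}\right),
\]
and define $\Phi_y,\Phi_z,\omega_y,\omega_z$ by permuting the coordinates. Each changes sign under the corresponding Vieta involution, so it may be viewed as a value on a directed edge of the Markoff graph. We first compute the divergence at a vertex.

\begin{lemma}\label{lem:flow}
We have $\Phi_x+\Phi_y+\Phi_z=-\sum_Pf(P)$ and $\omega_x+\omega_y+\omega_z=0$.
\end{lemma}

\begin{proof}
Subtracting the equations of $(x,y,z)$ and $P$ gives
\[
\sum_{\rm cyc}(x-x_P)\bigl(\Delta_x+\Delta_x(P)\bigr)=-(x-x_P)(y-y_P)(z-z_P).
\]
Divide by the product on the right and sum against $f$. The terms containing $\Delta_x(P)$ cancel under the Vieta involution in $x_P$, and likewise for $y$ and $z$. This proves the first identity. Since $x\Delta_x+y\Delta_y=2(\kappa-z^2)$, we have
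\[
\omega_x+\omega_y+\omega_z=\frac{2(\Delta_x\,dx+\Delta_y\,dy+\Delta_z\,dz)}{\Delta_x\Delta_y\Delta_z}=0.\qedhere
\]
\end{proof}

For any constant $c$, the form $\Omega_x\coloneqq d\Phi_x-c\,\omega_x$ and its two companions therefore satisfy
\begin{equation}\label{eq:div}
\Omega_x+\Omega_y+\Omega_z=0.
\end{equation}
The form $\Omega_x$ is $\Delta_x$ times a symmetric rational form in $y,z$. Replacing $\Delta_x$ by
\[
R(y,z)\coloneqq yz\,(1-4y^{-2}-4z^{-2}+4\kappa y^{-2}z^{-2})^{1/2}
\]
gives a formal form
\[
\Omega(y,z)=A(y,z)\frac{dy}y+A(z,y)\frac{dz}z,\qquad A\in K[[y^{-2},z^{-2}]],
\]
with no constant term. In degree two, both $d\Phi_x$ and $\omega_x$ contribute multiples of $y^{-3}dy+z^{-3}dz$, the latter with coefficient $-1$. We fix the unique $c$ for which these terms cancel. Then $\Omega$ depends linearly on $f$. The \emph{order} of $f$ is the least total degree in $y^{-1},z^{-1}$ of a term of $A$. If it is finite, it is even and at least $4$.

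We use the usual parametrization of the conics on which $x$ is constant:
\begin{equation}\label{eq:param}
x=\zeta+\zeta^{-1},\qquad y=u+v,\qquad z=\zeta u+\zeta^{-1}v,\qquad uv=r(\zeta)\coloneqq\frac{x^2-\kappa}{x^2-4}.
\end{equation}
Distinct values of $x^2$ give distinct values of $r$. For $\zeta\in K\setminus\{0,\pm1\}$ and $m\geq1$, define the moment
\[
M_m(\zeta)\coloneqq\sum_{x_P=\zeta+\zeta^{-1}}f(P)\,(u_P^m+v_P^m).
\]
The next proposition shows that the first few moments which do not vanish identically are nonzero at most of the relevant roots of unity.

\begin{proposition}\label{prop:order}
A nonzero weight $f$ has finite order $n$. There is a series $\gamma(y)=\sum_{j\geq0}\gamma_jy^{-n-2j}$ with $\gamma_0\neq0$ such that
\begin{equation}\label{eq:A}
A(y,z)\equiv\gamma(y)\pmod{y^{-n}z^{-n}}.
\end{equation}
Put
\[
B_n\coloneqq\gamma_0,\qquad B_{n+2}\coloneqq\gamma_1-(n+2)\gamma_0r,\qquad
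B_{n+4}\coloneqq\gamma_2-(n+4)\gamma_1r+\tfrac12(n+1)(n+4)\gamma_0r^2.
\]
Then the following hold for $\zeta\in K\setminus\{0,\pm1\}$.
\begin{enumerate}
\item If $0<m<n$ and $p\nmid m$, then $M_m(\zeta)=0$.
\item Let $m\in\{n,n+2,n+4\}$ with $m<2n$. If $\zeta^m=1$ and $B_m(r(\zeta))\neq0$, then $p\nmid m$ and $M_m(\zeta)\neq0$.
\item The number $n+2$ is not divisible by $4p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\Omega_z=0$, and write $D(x,y)=\Delta_z^2$ and $\nu=\nu(x,y)$. The coefficient of $dx$ gives
\[
D\,\partial_x\nu+\tfrac12(\partial_xD)\,\nu=\frac{cy}{\kappa-x^2}.
\]
If $f(P)\neq0$, the points above $(x_P,y_P)$ have total weight $f(P)$ or $2f(P)$, so $\nu$ has a pole along $x=x_P$. Also $D(x_P,y)$ is not identically zero, because $\kappa\neq4$. The left side thus has a double pole, which is impossible. Hence $n$ is finite.

Now regard $\zeta$ and $u$ as variables. The twist $\tau(x,y,z)=(x,z,xz-y)$ acts by $u\mapsto\zeta u$, and $\tau^*\Omega_z=-\Omega_y$. As series in $\zeta^{-1}$ and $u^{-1}$, we have
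\[
\Delta_z=(\zeta-\zeta^{-1})(u-v)=R(x,y),\qquad\Delta_x=-R(y,z).
\]
Thus $\Omega_z=\Omega(x,y)$, and \eqref{eq:div} becomes
\begin{equation}\label{eq:cob}
\Omega_z-\tau^*\Omega_z=\Omega(y,z).
\end{equation}
Write
\[
\Omega_z=\sum_{m\geq0}\Bigl(U_m\frac{du}u+V_m\frac{d\zeta}\zeta\Bigr)u^{-m},\qquad U_m,V_m\in K(\zeta).
\]
The two coefficients of $u^{-m}$ on the left of \eqref{eq:cob} are $(1-\zeta^{-m})U_m$ and $(1-\zeta^{-m})V_m-\zeta^{-m}U_m$. The right side is $O(u^{-n})$. It follows that $U_m=0$ for $m<n$ and $V_m=0$ for $0<m<n$.

Therefore $\Omega(x,y)\equiv\gamma(x)\,dx/x$ modulo $y^{-n}$, for some series $\gamma$. In other words, $A(y,z)\equiv\gamma(y)$ modulo $z^{-n}$, and $A(y,z)\equiv0$ modulo $y^{-n}$. This gives \eqref{eq:A}, and $\gamma_0\neq0$ by the definition of $n$.

Let $\eta=\gamma(y)\,dy/y$. Substituting $y=u+r/u$, we obtain
\[
\eta=\sum_{m\geq n}\Bigl(B_m\frac{du}u+C_m\frac{d\zeta}\zeta\Bigr)u^{-m},
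\]
where $B_n,B_{n+2},B_{n+4}$ are as stated and $C_{n+2}=\gamma_0\zeta r'(\zeta)$. By \eqref{eq:A}, we have $\Omega(y,z)=\eta+\tau^*\eta+O(u^{-2n})$. So for $n\leq m<2n$,
\begin{align}
(1-\zeta^{-m})U_m&=(1+\zeta^{-m})B_m,\label{eq:U}\\
(1-\zeta^{-m})V_m&=(1+\zeta^{-m})C_m+\zeta^{-m}(B_m+U_m).\label{eq:V}
\end{align}

We next locate the poles of $U_m$ and $V_m$. Let $D_m$ be the Dickson polynomial, defined by $D_m(u+v,uv)=u^m+v^m$. For $m\geq1$, the coefficient of $u^{-m}$ in $\Phi_z$ is
\[
\phi_m(\zeta)=(\zeta-\zeta^{-1})\sum_P\frac{f(P)\,D_m(y_P,r(\zeta))}{x-x_P}.
\]
At a point $\zeta\neq0,\pm1$ it has at most a simple pole, and it has one exactly when $M_m(\zeta)\neq0$. The coefficient of $du/u$ in $\omega_z$ is $x/\bigl((\zeta-\zeta^{-1})(\kappa-y^2)\bigr)$. Hence $U_m+m\phi_m$ is regular at all such points. This proves (1), and together with \eqref{eq:U} it proves (2).

Finally, suppose that $4p$ divides $m=n+2$. Then $B_m$ is constant, and it vanishes by (2) with $\zeta=i$. So $U_m=0$, and the right side of \eqref{eq:V} has a simple zero at $\zeta=i$. Since $\kappa\neq0$, all coefficients of $\omega_z$ are regular at $i$, so $V_m$ has at most a double pole there. The left side then vanishes to order at least $p-2$. This contradiction proves (3).
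\end{proof}

\section{Finding cusps}\label{sec:cusps}

In this section we prove Theorem~\ref{thm:cusp}. Write $\kappa-2=\lambda+\lambda^{-1}$, and let $N\geq3$ be the order of $\lambda\in K^\times$. Call $\zeta\in K^\times$ \emph{ordinary} if $\zeta^2\notin\{1,\lambda,\lambda^{-1}\}$, that is, if $x^2\notin\{4,\kappa\}$.

\subsection{Proof Overview}\label{sub:overview}

Suppose that an orbit has no cusp, and let $n=2h$ be the order of its indicator function. The linear polynomial $B_{n+2}$ must then have its only root at $x=0$. Apart from one degenerate case, this makes $M_n$ nonzero at all ordinary $n$-th roots of unity, and $M_{n+2}$ nonzero at all ordinary $(n+2)$-th roots other than $\pm i$.

On the other hand, the orbit is stable under a Galois group which multiplies $u$ by ratios of Jacobi sums. A nonzero moment $M_m$ forces these ratios to be $m$-th roots of unity. This says that a certain real number, with explicit digits in base $p$, has denominator $m$. For the angles $1/h$ and $1/(h+1)$, the two numbers share too many digits to have denominators $2h$ and $2h+2$.

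Galois conjugation of degenerate covers is also used by Chen \cite{Chen26}, to find a place of bad reduction. Our ratio of Jacobi sums is the arithmetic counterpart of the gamma factor in Jimbo's formula \cite{Jimbo}.

\subsection{The Proof}

The points of $X_\kappa(K)$ are the conjugacy classes of representations $\rho\colon\langle\alpha,\beta\rangle\to\SL_2(K)$ of a free group with $\tr\rho([\alpha,\beta])=\kappa-2$, via the traces of $\alpha,\beta,\alpha\beta$. The mapping class group $\SL_2(\ZZ)$ of the punctured torus acts through a subgroup of $\Gamma$. The first lemma is a form of Martin's reduction of polynomials \cite{Martin2}.

\begin{lemma}\label{lem:rigid}
Two $\SL_2(\ZZ)$-orbits in $X_\kappa(K)$ with the same multiset of first coordinates are equal.
\end{lemma}

\begin{proof}
For a polynomial, let $\ell$ be the difference of its sums over the two orbits. Then $\ell$ is invariant under cyclic permutation and under $(x,y,z)\mapsto(y,x,xy-z)$. We show by induction on the degree that $\ell$ kills every monomial. It kills powers of one variable by hypothesis. If $xyz$ divides the monomial, the equation of $X_\kappa$ lowers the degree. For $a,b\geq1$, writing $xy=z+(xy-z)$ gives
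\[
\ell(x^ay^b)=\ell(x^{a-1}y^{b-1}z)+\ell(x^{b-1}y^{a-1}z).
\]
So $\ell=0$. Every function on a finite set is a polynomial, so the orbits coincide.
\end{proof}

An \emph{angle} is an isomorphism $\theta$ from $K^\times$ onto the prime-to-$p$ part of $\QQ/\ZZ$. If $\theta$ is an angle, so are $p\theta$ and $\theta/p$. Write $\{a\}$ for the fractional part of $a$ and $\|a\|$ for its distance to $\ZZ$. Put
\[
w(a,b)\coloneqq\{a+b\}+\{a-b\}-2\{a\}=2\lfloor a\rfloor-\lfloor a+b\rfloor-\lfloor a-b\rfloor .
\]
For $0<|a|\leq1/2$, this is the sign of $a$ if $|a|<\|b\|$, and it is $0$ if $|a|>\|b\|$. For ordinary $\zeta$, define
\[
F_\zeta(\theta)\coloneqq\sum_{j\geq1}w\bigl(p^j\theta(\zeta^2),p^j\theta(\lambda)\bigr)\,p^{-j}.
\]
Then
\begin{equation}\label{eq:F}
|F_\zeta(\theta)|\leq\frac1{p-1}\leq\frac1{16},\qquad
pF_\zeta(\theta/p)=w\bigl(\theta(\zeta^2),\theta(\lambda)\bigr)+F_\zeta(\theta).
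\end{equation}

We use the following known facts.

\smallskip\noindent\emph{The Tate curve} \cite{IN,Nakamura}. Consider the Tate curve minus its origin, over the field of Puiseux series with coefficients in $\overline\QQ$. Its fundamental group is the profinite completion of $\langle\alpha,\beta\rangle$, where $\alpha$ is the vanishing cycle. The group $\Gal(\overline\QQ/\QQ)$ acts on the coefficients, and hence on local systems. It acts through the fundamental group of the moduli stack of elliptic curves over $\QQ$, so it permutes the $\SL_2(\ZZ)$-orbits. It raises the conjugacy classes of $\alpha$ and $[\alpha,\beta]$ to the power given by the cyclotomic character. A local system is the same as a pair $(\cL,\iota)$, where $\cL$ is a local system on $Y=\PP^1\setminus\{0,1,\infty\}$ over $\overline\QQ$, and $\iota$ identifies its fibers at the tangential base points $t=0$ and $1/t=0$, carrying one local monodromy to the inverse of the other. This description is Galois equivariant.

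\smallskip\noindent\emph{Jacobi sums} \cite{Weil}. Let $a,b\in\frac1L\ZZ/\ZZ$ with $a,b,a+b\neq0$. The Jacobi sums with these exponents define a character $j_{a,b}$ of the ideals of $\QQ(\mu_L)$ prime to $L$. For $\xi\equiv1\pmod{L^2}$,
\begin{equation}\label{eq:weil}
j_{a,b}((\xi))=\prod_{e\in(\ZZ/L)^\times}\sigma_e^{-1}(\xi)^{\{ea\}+\{eb\}-\{ea+eb\}},
\end{equation}
where $\sigma_e$ raises roots of unity to the power $e$. The other sign convention for $(a,b)$ only changes the sign of $w$ below.

\begin{lemma}\label{lem:galois}
If $\zeta$ is ordinary and $M_m(\zeta)\neq0$ for some weight, then $mF_\zeta(\theta)\in\ZZ$ for every angle $\theta$.
\end{lemma}

\begin{proof}
There is an $\SL_2(\ZZ)$-orbit $O$ such that $u^m+v^m$ has nonzero sum over the set $O_\zeta$ of its points with $x=\zeta+\zeta^{-1}$. Choose a finite field $\FF\subset K$ containing $\lambda$ and the eigenvalues of $\rho(\alpha)$ for all $\rho\in O$. Put $L=|\FF^\times|=p^s-1$ and $k=\QQ(\mu_L)$, and identify $\FF$ with the residue field of a prime $\mathfrak p$ of $k$. Every $\sigma\in\Gal(\overline\QQ/k)$ preserves $\kappa$ and the first coordinate of each point of $O$. By Lemma~\ref{lem:rigid}, it preserves $O$, and hence $O_\zeta$.

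We compute this action. For a point of $O_\zeta$, the system $\cL$ has local eigenvalues $\zeta^{\pm1}$ at $0$ and $\infty$, and $\lambda^{\pm1}$ at $1$. As $\zeta$ is ordinary, a system with these eigenvalues is irreducible, so its three traces determine it. Euler's hypergeometric integral provides a model over $k$, as follows.

For $c\in\FF^\times$, let $\cK_c(\phi)$ be the Kummer sheaf with monodromy $c$ around a simple zero of the function $\phi$. Let $\mathcal H$ be the sheaf on the $t$-line obtained by taking $H^1_c$, in the variable $X$, of
\[
\cK_{\zeta^2/\lambda}(X)\otimes\cK_\lambda(1-X)\otimes\cK_\lambda(1-tX).
\]
On $Y$ it is a local system of rank two. Its local eigenvalues are $\{1,\zeta^{-2}\}$ at $0$, $\{1,\lambda^2\}$ at $1$, and $\{\lambda^{-1},\zeta^2/\lambda\}$ at $\infty$; see \cite[Chapter 8]{Katz}. We may therefore take
\[
\cL=\mathcal H\otimes\cK_\zeta(t)\otimes\cK_{1/\lambda}(1-t).
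\]
Setting $t=0$ identifies the $\zeta$-eigenline at $0$ with the first of the lines
\[
H^1_c\bigl(\cK_{\zeta^2/\lambda}(X)\otimes\cK_\lambda(1-X)\bigr),\qquad
H^1_c\bigl(\cK_{\zeta^2}(X)\otimes\cK_\lambda(1-X)\bigr).
\]
Writing $(1-tX)/(1-t)=(X-t^{-1})/(1-t^{-1})$ and setting $t^{-1}=0$ identifies the $\zeta^{-1}$-eigenline at $\infty$ with the second. Both cospecialization maps are injective: over $\mathbb C$, each is extension by zero from an open set whose complement is connected and noncompact.

The Galois group acts on these two lines by Jacobi sum characters modulo $\mathfrak p$. Let $J$ be their ratio. The map $\iota$ matches the two lines, so $\sigma$ multiplies $\iota$ by $J(\sigma)^{\pm1}$ on them. It acts by the inverse scalar on the other two eigenlines, because $\det\cL$ is geometrically constant. Now $u$ and $v$ are the diagonal entries of $\rho(\beta)$ in an eigenbasis of $\rho(\alpha)$. Hence $O_\zeta$ is invariant under $(u,v)\mapsto(cu,c^{-1}v)$ for every $c$ in the image of $J$. The nonzero sum forces $J^m=1$.

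Let $\theta$ be an angle, and put $a=\theta(\zeta^2)$ and $b=\theta(\lambda)$. After changing $\mathfrak p$ and the identification of its residue field, we may assume that each $c\in\FF^\times$ is the reduction of $\exp(2\pi\sqrt{-1}\,\theta(c))$. Then $J^{\pm1}$ is the reduction of $j_{a-b,b}/j_{a,b}$, whose exponents in \eqref{eq:weil} are $w(ea,eb)$. Choose $\xi\equiv1\pmod{L^2}$ which reduces to a generator $\delta$ of $\FF^\times$ modulo $\mathfrak p$, and to $1$ modulo the other primes above $p$. By \eqref{eq:weil}, the image of $J$ contains $\delta$ raised to the power
\[
\sum_{j=1}^sw(p^ja,p^jb)\,p^{s-j}=LF_\zeta(\theta).
\]
Since $J^m=1$, we get $mF_\zeta(\theta)\in\ZZ$.
\end{proof}

If $m\leq14$ in Lemma~\ref{lem:galois}, then $F_\zeta$ vanishes identically, by \eqref{eq:F}. The next lemma limits this possibility. Here $\mu$ and $\varphi$ are the functions of M\"obius and Euler.

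\begin{lemma}\label{lem:definite}
Let $\zeta$ be ordinary, and let $d$ be the order of $\zeta^2$. Then $F_\zeta$ is not identically zero in each of the following cases: $d=4$ and $N\neq6$; $d=5$ and $N=4$; $\varphi(d)\geq6$.
\end{lemma}

\begin{proof}
If $F_\zeta=0$, then \eqref{eq:F} gives $\|\theta(\lambda)\|<\|\theta(\zeta^2)\|$ for all $\theta$. So $2\cos2\pi\theta(\lambda)-2\cos2\pi\theta(\zeta^2)$ is a totally positive algebraic integer. The mean of its conjugates is at least $1$, that is,
\[
\frac{\mu(N)}{\varphi(N)}-\frac{\mu(d)}{\varphi(d)}\geq\frac12 .
\]
This excludes the first two cases, and forces $N=6$ in the third. But then an angle with $\theta(\zeta^2)=1/d$ gives $1/6<1/d$, whereas $d\geq7$.
\end{proof}

For the rest of the section, suppose that $O$ is a $\Gamma$-orbit with no cusp. Let $n=2h$ be the order of its indicator function $1_O$. All moments of $1_O$ vanish at $\zeta=i$. By Proposition~\ref{prop:order}(2), the number $h$ is odd, so $n\geq6$ and $n+4<2n$. Parts (2) and (3), applied to $m=n+2$, give
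\begin{equation}\label{eq:root}
p\nmid h+1,\qquad\gamma_1=(n+2)\gamma_0\kappa/4\neq0,\qquad B_{n+2}(r(\zeta))\neq0\ \text{ if }\zeta^2\neq\pm1 .
\end{equation}
Two more lemmas remove the special values of $h$.

\begin{lemma}\label{lem:powers}
We have $p\nmid h$, and $2h+1$ is not a power of $p$.
\end{lemma}

\begin{proof}
If $p\mid h$, then Proposition~\ref{prop:order}(2) shows that $\pm1$ are the only $n$-th roots of unity, so $h$ is a power of $p$. It is thus enough to exclude $n=Q-1$ and $n=2Q$, where $Q$ is a power of $p$.

In these cases $B_{n+4}$ has degree exactly one or two respectively, by \eqref{eq:root}. The number $h+2$ is odd, prime to $p$, and at least $11$, so $\varphi(h+2)\geq8$. The elements $\zeta^2$ of order $h+2$ therefore give at least four values of $r$. One of them is ordinary and is not a root of $B_{n+4}$. Proposition~\ref{prop:order}(2) and Lemma~\ref{lem:galois} give $(n+4)F_\zeta(\theta)\in\ZZ$ for all $\theta$.

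By \eqref{eq:F}, we have $QF_\zeta(\theta)\equiv F_\zeta(Q\theta)$ modulo $\ZZ$. So $F_\zeta(Q\theta)+3F_\zeta(\theta)$ is an integer in the first case, and $2F_\zeta(Q\theta)+4F_\zeta(\theta)$ is an integer in the second. This integer has absolute value at most $6/16$, so it is zero. Choosing $\theta$ to maximize $|F_\zeta|$ shows that $F_\zeta=0$, contrary to Lemma~\ref{lem:definite}.
\end{proof}

\begin{lemma}\label{lem:small}
We have $h\geq5$, and $h\geq7$ if $N=6$.
\end{lemma}

\begin{proof}
Suppose first that $N\notin\{4,6\}$ and $h=3$. Take $\zeta^2$ of order $4$. Then $M_8(\zeta)\neq0$ by \eqref{eq:root} and Proposition~\ref{prop:order}(2). This contradicts Lemmas~\ref{lem:galois} and~\ref{lem:definite}.

For $N\in\{4,6\}$ we use the classical finite orbits; see \cite[Section 11]{MW} or \cite[Section 2]{Martin2}. Put $\phi_\pm=(1\pm\sqrt5)/2$. Up to permutations and changes of two signs, each row below is closed under the Vieta involutions. The last column gives $\chi\coloneqq1-8y^2z^2/\kappa^2$ at the points of that orbit with $x=0$. There are four or eight such points.
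\[
\begin{array}{c|l|c}
\kappa&\text{triples}&\chi\\\hline
2,\,3&(0,0,\sqrt\kappa)&1\\
2&(0,1,1),\ (1,1,1)&-1\\
3&(0,1,\sqrt2),\ (1,\sqrt2,\sqrt2)&-7/9\\
3&(0,\phi_+,\phi_-),\ (-1,\phi_+,\phi_-),\ (1,1,\phi_+),\ (1,1,\phi_-)&1/9
\end{array}
\]
When $x=0$ we have $u^{4j}+v^{4j}=2(\kappa/4)^{2j}T_j(\chi)$, where $T_j$ is the Chebyshev polynomial. By \eqref{eq:A}, raising the order of a weight by two imposes one linear condition.

Let $N=4$, so that $\kappa=2$. Some nonzero combination $f$ of $1_O$ and the indicators of the two listed orbits has order at least $8$. If the order is $8$, then $B_{10}$ has degree one, so $M_{10}(\zeta)\neq0$ for some $\zeta^2$ of order $5$. This contradicts Lemmas~\ref{lem:galois} and~\ref{lem:definite}. So the order is at least $10$, and $M_4(i)=M_8(i)=0$. The matrix $(T_j(\chi))$ with $j=1,2$ and $\chi=\pm1$ is invertible. Hence $f$ is a multiple of $1_O$, and $n\geq10$.

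Let $N=6$, so that $\kappa=3$. Some nonzero combination $f$ of $1_O$ and the indicators of the three listed orbits has order at least $10$. If the order is $10$ or $12$, then $B_{14}$ has degree two or one. The elements $\zeta^2$ of order $7$ give three values of $r$, so $M_{14}(\zeta)\neq0$ for one of them. This is the same contradiction. So the order is at least $14$, and $M_4(i)=M_8(i)=M_{12}(i)=0$. The matrix $(T_j(\chi))$ with $j=1,2,3$ and $\chi=1,-7/9,1/9$ has determinant $\pm13\cdot2^{12}/3^{10}\neq0$. Hence $f$ is a multiple of $1_O$, and $n\geq14$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:cusp}]
We keep the cusp-free orbit $O$. Let $\mathcal B$ be the set of $b\in\QQ/\ZZ$ of order $N$ with $\|b\|>1/h$. If $N\notin\{4,6\}$, some element of order $N$ has $\|b\|\geq3/10$. Indeed, one may take $\frac12-\frac1{2N}$, $\frac12-\frac1N$, or $\frac12-\frac2N$, according as $N$ is odd, divisible by $4$, or neither. So $\mathcal B$ is nonempty in all cases, by Lemma~\ref{lem:small}.

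Fix $b\in\mathcal B$ and an angle with $\theta(\lambda)=b$. Choose $\zeta,\zeta'$ with $\theta(\zeta^2)=1/h$ and $\theta(\zeta'^2)=1/(h+1)$. Both are ordinary. By Proposition~\ref{prop:order}(2) and \eqref{eq:root}, the moments $M_{2h}(\zeta)$ and $M_{2h+2}(\zeta')$ are nonzero. Put $F=F_\zeta(\theta)$ and $F'=F_{\zeta'}(\theta)$. Lemma~\ref{lem:galois}, applied to $\theta/p$, and \eqref{eq:F} give
\[
2h(1+F)\in p\ZZ,\qquad(2h+2)(1+F')\in p\ZZ.
\]
Subtracting, we find that $d\coloneqq h(F-F')$ lies in $1+F'+\frac p2\ZZ$. Therefore
\begin{equation}\label{eq:gap}
d\geq\frac{p-2}{p-1}\qquad\text{or}\qquad d\leq-\frac{p(p-3)}{2(p-1)}.
\end{equation}
Let $j\geq1$ be the first index at which the digits $w_j=w(p^j/h,p^jb)$ and $w'_j=w(p^j/(h+1),p^jb)$ differ. Then $d$ has the sign of $w_j-w_j'$, and $|d|\leq2hp^{1-j}/(p-1)$.

Suppose that $w_j>w'_j$. Then \eqref{eq:gap} gives $p^j\leq2hp/(p-2)<3h$. As a function of its first argument, $w$ increases only at integers. So there is $c\in\{1,2\}$ with $p^j/(h+1)<c\leq p^j/h$. This means $p^j=h$ or $p^j=2h+1$, contrary to Lemma~\ref{lem:powers}.

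Hence $w_j<w_j'$, and \eqref{eq:gap} gives $p^j/h\leq4/(p-3)\leq2/7$. Thus $w_j=0$ and $w_j'=1$, so that
\[
\|p^jb\|\in I_j\coloneqq\Bigl(\frac{p^j}{h+1},\frac{p^j}h\Bigr)\subset\Bigl(\frac1h,\frac27\Bigr).
\]
We have defined a map $b\mapsto p^{j(b)}b$ from $\mathcal B$ to itself. The intervals $I_j$ are disjoint, so the image determines $j(b)$ and then $b$. The map is therefore bijective, and every $b\in\mathcal B$ has $\|b\|$ in one of these intervals. Since $2/7<3/10$, we must have $N\in\{4,6\}$. Then $1/N\in I_j$ for some $j$, that is, $h<Np^j<h+1$. This is impossible.
\end{proof}

\section{Splitting the surface}\label{sec:split}

We now work in $\PSL_2(K)=\PGL_2(K)$, and use the same letter for an element and for a lift to $\SL_2(K)$. The involutions are the elements of trace zero. A subgroup is \emph{reducible} if it fixes a point of $\PP^1(K)$. A \emph{Klein group} is a copy of $(\ZZ/2\ZZ)^2$; it is irreducible. A finite abelian subgroup that is irreducible, or contains an involution, is cyclic or Klein. For a pair $(a,b)$ put
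\[
\kappa(a,b)\coloneqq\tr[a,b]+2=4-\det(ab-ba).
\]
The pair is reducible exactly when $\kappa=4$. We call it \emph{generic} if $\kappa\notin\{0,4\}$. By Theorem~\ref{thm:cusp}, some primitive word in a generic pair is an involution. By the Euclidean algorithm, some primitive word in a pair generating a cyclic group is trivial. Likewise, some primitive word in a reducible pair is unipotent or trivial.

A homomorphism $\rho$ on $\pi_g$ is \emph{split} if each group $\langle\rho(\alpha_j),\rho(\beta_j)\rangle$ is cyclic or Klein. These $g$ groups are its \emph{blocks}. This section proves the following proposition.

\begin{proposition}\label{prop:split}
For $g\geq2$, every $\Mod_g$-orbit in $E_g(\PSL_2(\FF_q))$ contains a split epimorphism.
\end{proposition}

We use one computation twice. Let $c=\pm(1+E)$ with $E\neq0$ nilpotent, and let $\xi$ be the fixed point of $c$. Then
\begin{equation}\label{eq:unip}
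c^kwc^{-k}=w+k(Ew-wE)-k^2EwE .
\end{equation}
If $w$ does not commute with $E$, this is a nonconstant polynomial in $k$ whose leading coefficient is a nonzero multiple of $E$. Its degree is one if $w$ fixes $\xi$, and two otherwise.

A \emph{handle} is an embedded one-holed torus. We apply the terms above to a handle through the image of its fundamental group.

\begin{lemma}\label{lem:handle}
Let $S$ be a compact connected oriented surface of positive genus, and let $\rho\colon\pi_1(S)\to\PSL_2(K)$. Assume that $S$ is closed of genus at least two, or that it has two boundary curves mapping to involutions. If no handle is generic, then the image of $\rho$ is reducible or abelian.
\end{lemma}

\begin{proof}
Take a handle and a base point on its boundary. Any nonseparating simple curve in it is the first member of a basis $(a,b)$ with boundary loop $c=a^{-1}b^{-1}ab$. If $w$ is a simple loop outside the handle, suitably oriented, then $(a,bw)$ is a basis of another handle. Such loops $w$, together with $a$ and $b$, generate $\pi_1(S)$. We identify loops with their images.

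Suppose that the handle has $\kappa=0$ and is not Klein. Then $c=-(1+E)$ with $E\neq0$ nilpotent, and we may choose the basis with $\tr a\neq0$. Since $ac=b^{-1}ab$ has the same trace as $a$, the element $a$ fixes neither $\xi$ nor $b\xi$. These are the kernel and the image of $bE$, so $\det(abE-bEa)\neq0$.

Twisting along $c$ gives the handles $(a,bc^kwc^{-k})$. If $w$ does not commute with $E$, then by \eqref{eq:unip} their invariant $\kappa$ is a nonconstant polynomial in $k$ of degree at most four. It takes more than two values on $\FF_p$, so one of these handles is generic. Hence every $w$ commutes with $E$. An involution does not commute with $E$, so $S$ is closed. But then the complement of the handle has abelian image, which makes $c$ trivial, a contradiction.

So every handle is Klein or reducible. If some nonseparating curve $a$ is a nontrivial unipotent, then $b$ and all $bw$ fix its fixed point, and $\rho$ is reducible. Otherwise every reducible handle is cyclic, so every handle is abelian. Each nonseparating simple loop $a$ then commutes with $b$ and all $bw$, and is central. Such loops generate the image.
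\end{proof}

A sphere with $l$ holes, all mapping to involutions, gives a tuple $(s_1,\dots,s_l)$ of involutions with product $1$, on which the braid group acts. Call the tuple \emph{degenerate} if it generates a reducible group containing a noncyclic $p$-group.

Any three entries can be braided to the front without being changed. The braids on these three act on $(s_1s_2,s_2s_3)$ through $\SL_2(\ZZ)$. In this way every primitive word in that pair becomes $s_1s_2$, up to conjugacy and inversion. The Gram determinant of the traceless matrices $s_1,s_2,s_3$ gives
\[
\kappa(s_1s_2,s_2s_3)=4-\tr(s_1s_2s_3)^2 .
\]
Accordingly, we call a triple \emph{generic} if the trace of its product is not $0$ or $\pm2$. This trace is zero exactly when the three matrices are linearly dependent.

\begin{lemma}\label{lem:planar}
Let $(s_1,\dots,s_l)$ be nondegenerate, with $l\geq4$. After braiding, $s_1$ and $s_2$ commute, and the tuple $(s_1s_2,s_3,\dots,s_l)$, with its first entry omitted if trivial, is nondegenerate. If $l=4$, we can arrange that $s_1=s_2$.
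\end{lemma}

\begin{proof}
Suppose that some braid-equivalent tuple contains a generic triple. Braiding within it makes $s_1s_2$ an involution. The shorter tuple still generates $s_1s_2s_3$. It is nondegenerate, because a reducible group generated by involutions has only the traces $0$ and $\pm2$.

Assume from now on that no generic triple occurs. We first find a commuting pair.

\smallskip\noindent\textbf{Case 1: every triple has product of trace zero.} This always holds if $l=4$. The matrices $s_j$ lie in a plane, so their pairwise products lie in a torus or in a unipotent group. In the second case the $s_j$ have a common fixed point. By nondegeneracy, $\langle s_1s_2,s_2s_3\rangle$ is cyclic in both cases. Braiding therefore gives $s_1=s_2$.

\smallskip\noindent\textbf{Case 2: $c=s_1s_2s_3$ has trace $\pm2$.} If $c$ is trivial, then $s_2$ and $s_3$ commute. Otherwise write $c=\pm(1+E)$. Twisting around the first three holes shows that $\tr(s_2s_3c^ks_4c^{-k})\in\{0,\pm2\}$ for all $k$. This polynomial has degree at most two, so it is constant. By \eqref{eq:unip}, we get $\tr(s_2s_3E)=0$, so $s_2s_3$ fixes $\xi$. Then $s_1$ fixes $\xi$, and $s_2s_3=s_1c$ is an involution. Again $s_2$ and $s_3$ commute.

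\smallskip
So we may assume that $s_1$ and $s_2$ commute. Suppose that the shorter tuple is degenerate, with fixed point $\infty$. Then $s_1$ does not fix $\infty$, since otherwise the original tuple would be degenerate. For $3\leq j<k$, the product $s_js_k$ is a translation by some $t_{jk}\in K$, and two of the $t_{jk}$ are linearly independent over $\FF_p$. We have $\tr(s_1s_js_k)=\pm et_{jk}$, where $e\neq0$ is the lower left entry of $s_1$. One of these triples is therefore generic, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:split}]
Call a simple closed curve \emph{special} if its image has order at most two. Start with $S=\Sigma_g$. While $S$ has positive genus and irreducible nonabelian image, Lemma~\ref{lem:handle} gives a generic handle. Cut $S$ along a nonseparating curve in this handle that maps to an involution. The handle becomes a pair of pants with boundary traces $0,0,\kappa-2$. Its image is irreducible, so the new surface again has irreducible image.

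If the image becomes abelian, it is Klein. All curves are then special, and we cut arbitrarily until the genus is zero. In either case we reach a planar surface with special boundary. After capping the boundary curves with trivial image, its tuple is nondegenerate.

Repeated use of Lemma~\ref{lem:planar} now gives disjoint special curves that cut $\Sigma_g$ into planar pieces, each with at most three boundary curves of nontrivial image. Compress $\Sigma_g$ along the curves of trivial image, by cutting and capping with discs. Each resulting closed surface is a sphere, a torus containing a curve that maps to an involution, or a union of pairs of pants with Klein images.

In the last case, two distinct adjacent pairs of pants form a four-holed sphere with nondegenerate tuple. By Lemma~\ref{lem:planar}, it contains an essential curve of trivial image. Compressing along this curve replaces the two pairs of pants by annuli. After finitely many steps, only spheres and tori remain, and each torus has cyclic or Klein image.

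The surface $\Sigma_g$ is recovered by attaching tubes whose meridians have trivial image. It is thus a connected sum, along curves of trivial image, of these tori and of tori with a meridian of trivial image. A system of standard generators adapted to this sum makes $\rho$ split.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Let $G=\PSL_2(\FF_q)$ and $g\geq3$. For a split epimorphism, $\varepsilon$ is $-1$ raised to the number of Klein blocks. The group $\SL_2(\ZZ)$ is transitive on the generating pairs of a cyclic or Klein group, so the blocks determine the orbit. In particular, a cyclic block $\langle z\rangle$ may be written as the pair $(1,z)$. The following \emph{moves} preserve the orbit:
\begin{enumerate}
\item permuting the blocks;
\item conjugating one block by an element of the group generated by the others;
\item replacing a cyclic block $\langle z\rangle$ by $\langle hzh'\rangle$, with $h,h'$ in the group generated by the others.
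\end{enumerate}
Move (2) drags a handle around a loop in the rest of the surface. Move (3) drags the two feet of a tube. The other blocks are unchanged, because the curves being dragged have trivial image. These moves include the Nielsen moves on two cyclic blocks. We need two further operations.

\begin{lemma}\label{lem:merge}
Consider a split epimorphism.
\begin{enumerate}
\item Suppose that two Klein blocks contain involutions $s$ and $s'$, respectively, such that $ss'$ has odd order. Then the orbit contains a split epimorphism with fewer Klein blocks.
\item Two blocks given by pairs $(s,t)$ and $(s,z)$, with $s$ an involution, can be replaced by a cyclic block and a conjugate of $\langle s,tz\rangle$ or $\langle s,tz^{-1}\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cut the genus two summand along the curves mapping to $s$ and $s'$. This gives a four-holed sphere with tuple $(s,s,s',s')$. Let $d$ be the order of $ss'$. The $d$-th power of the half twist on the middle two holes fixes the tuple, and it exchanges these holes because $d$ is odd. So a curve of trivial image encloses one side of each cut curve, and this curve is nonseparating. Compressing along it leaves a torus whose image contains an involution. The two blocks are replaced by this torus and a cyclic block.

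(2) Apply the same construction with $s'=s$. The torus has a basis consisting of a curve mapping to $s$ and a curve crossing each cut curve once. The image of the latter is $t^{\pm1}z^{\pm1}$, up to a power of $s$.
\end{proof}

Fix an orbit, and a split epimorphism in it with the fewest Klein blocks. By Dickson's theorem \cite{Dickson}, a finite subgroup of $\PGL_2(K)$ is of one of two kinds. It is \emph{small} if it is reducible, dihedral, $A_4$, $S_4$, or $A_5$. Otherwise it is conjugate to $\PSL_2(\FF_{q_0})$ or $\PGL_2(\FF_{q_0})$ for a power $q_0$ of $p$, and we call it \emph{large of level $q_0$}. The next two lemmas follow the strategy of Gilman \cite{Gilman} and Garion \cite{Garion} for generating tuples. The \emph{axis} of a nontrivial element is the line spanned by its traceless part. Orthogonality of axes refers to the trace form.

\begin{lemma}\label{lem:large}
After some moves, two of the blocks generate a large group.
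\end{lemma}

\begin{proof}
Suppose not. Two Klein groups generating a small group either share an involution or generate $S_4$ or $A_5$. In all cases Lemma~\ref{lem:merge}(1) applies. So there is at most one Klein block. Among all sequences of moves, choose a cyclic block $\langle a\rangle$ of the largest possible order $d$. Clearly $d\geq2$.

\smallskip\noindent\textbf{Case 1: $d\geq6$.} Each other block generates a reducible or dihedral group with $a$. If $a$ is unipotent, all blocks fix its fixed point, which is impossible. So we may assume that $a$ fixes $0$ and $\infty$. Each block fixes $0$, fixes $\infty$, or preserves $\{0,\infty\}$, while $G$ does none of these. Up to symmetry, there is then a cyclic block $\langle z\rangle$ fixing $\infty$ but not $0$, and an element $h$ of another block that either fixes $0$ but not $\infty$, or exchanges them. The element $zh$ fixes neither point and does not preserve the pair. Replacing $z$ by $zh$ gives a contradiction.

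\smallskip
In the remaining cases no block can become a nontrivial unipotent group. By Nielsen moves, two cyclic blocks generating a reducible group must then generate a cyclic group.

\smallskip\noindent\textbf{Case 2: $d\in\{4,5\}$.} Some block $A$ does not normalize $\langle a\rangle$. For any such block, $H=\langle a,A\rangle$ is $S_4$ if $d=4$, and $A_5$ if $d=5$.

If there is a Klein block $V$, we can arrange that $V\subset H$. This is clear if we can take $A=V$, possibly after conjugating $a$. Otherwise $A=\langle z\rangle$, and $V$ normalizes both $\langle a\rangle$ and $z\langle a\rangle z^{-1}$. It then contains the two involutions with the same axes as these groups. If $d=5$, multiplying $a$ by the first gives a block of order $10$, which is impossible. If $d=4$, they are $a^2$ and $za^2z^{-1}$, so $V\subset H$.

Let $\Lambda$ be the set of axes of the $H$-conjugates of $a$. It has three elements if $d=4$ and six if $d=5$. For two non-isotropic lines, let $\cos^2$ be the squared inner product of unit vectors on them. By Schur's lemma,
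\[
\sum_{\ell\in\Lambda}\cos^2(\ell,\ell')=|\Lambda|/3
\]
for every non-isotropic $\ell'$. Distinct members of $\Lambda$ have $\cos^2=e$, where $e=0$ if $d=4$ and $e=1/5$ if $d=5$.

Let $\langle z\rangle$ be a cyclic block other than $\langle a\rangle$ and $A$. For $h,h'\in H$, the element $hzh'$ either normalizes $\langle a\rangle$ or generates $S_4$ or $A_5$ with it. So each line of $z\Lambda$ either belongs to $\Lambda$ or has $\cos^2=e$ with every line of $\Lambda$. The second option contradicts the displayed sum. Hence all blocks preserve $\Lambda$, which $G$ cannot do.

\smallskip\noindent\textbf{Case 3: $d\leq3$.} Let $\langle z\rangle$ be a cyclic block, and suppose that the other blocks generate a group containing a Klein group $V$. Expanding $z$ in the quaternion basis given by $V$ yields $\sum_{v\in V}\tr(zv)^2=4$. Each $zv$ has order at most three. So either $z\in V$ or all four terms equal $1$. In both cases $z$ lies in the unique $A_4$ containing $V$.

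If there is a Klein block, it follows that $G\subset A_4$. If two blocks generate $A_4$, $S_4$, or $A_5$, it follows that they generate $G$. Both are absurd. So all blocks are cyclic, and any two generate a cyclic or dihedral group. If $d=2$, they commute, since their product has order at most two. For either value of $d$, every block normalizes $\langle a\rangle$, a contradiction.
\end{proof}

We note that a pair generating a large group has a primitive word of trace different from $0$ and $\pm2$. Otherwise the relation $\tr(ab)+\tr(ab^{-1})=\tr a\tr b$ would make the pair reducible or Klein.

\begin{lemma}\label{lem:generate}
After some moves, two of the blocks generate $G$.
\end{lemma}

\begin{proof}
Choose the moves and blocks $A_1,A_2$ so that $H=\langle A_1,A_2\rangle$ is large of maximal level $q_0$. After conjugation in $\PGL_2(K)$, we have $H_0\subset H\subset M$, where $H_0=\PSL_2(\FF_{q_0})$ and $M=\PGL_2(\FF_{q_0})$. If every block lies in $M$, then $G=[G,G]\subset H_0$ and we are done. Suppose that a block $A_3$ does not.

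We may assume that $A_1$ is Klein, or is generated by a semisimple element of order greater than two. Let $a$ be an involution of $A_1$ in the first case, and this generator in the second. Let $v$ be an $\FF_{q_0}$-rational vector on the axis of $a$.

We may also assume that some $z\in A_3$ has an axis that is not $\FF_{q_0}$-rational. If $A_3$ is Klein, any of its involutions outside $M$ will do. If $A_3=\langle z\rangle$ has a rational axis, then $z$ is represented by $t+X$, with $X$ rational and traceless and $t\notin\FF_{q_0}$. Take $h\in H_0$ not commuting with $X$. The traceless parts of $h$ and $Xh$ are linearly independent, so we may replace $z$ by $zh$.

Let $z_0$ be the traceless part of $z$. As $h$ runs over $H_0$, the vector $v^h=hvh^{-1}$ is uniformly distributed on a smooth affine quadric with at least $q_0(q_0-1)$ points. The map $X\mapsto\tr(Xz_0)$ has rank at least two over $\FF_{q_0}$, so its fibers are points or parallel lines. At most two of these lines lie on the quadric, and every other fiber meets it in at most two points. Note that $\tr(a^hz)$ is a nonconstant affine function of $\tr(v^hz_0)$.

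Discard $h$ if $\tr(a^hz)^2$ lies in a field with at most $q_0$ elements, if $a^hz$ has order five, if $\kappa(a^h,z)=4$, or if $\tr(v^hz_0)=0$. This removes at most $\frac{17}8q_0+7$ values of $\tr(v^hz_0)$, and hence at most $\frac{25}4q_0+14$ points of the quadric.

If $A_3$ is Klein, also discard $h$ when $v^h$ is orthogonal to one of its three axes. If $A_3$ is cyclic and $A_1$ is Klein, discard $h$ when $z_0$ is orthogonal to one of the three axes of $A_1^h$. A plane meets such a quadric in at most $2q_0$ points. Since $q_0\geq17$, the proportion discarded is at most
\[
\frac{\frac{49}4q_0+14}{q_0(q_0-1)}<1 .
\]

For a remaining $h$, the group $\langle A_1^h,A_3\rangle$ is irreducible and contains an element of order greater than five. It is not dihedral. Indeed, in a dihedral group containing a Klein group, every axis is orthogonal to an axis of that Klein group. If neither block is Klein, a dihedral group would force $z$ to commute with $a^h$ or to have axis orthogonal to $v^h$. So this group is large, and its level exceeds $q_0$ because of $\tr(a^hz)^2$. Conjugating $A_3$ by $h^{-1}$ contradicts the choice of $q_0$.
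\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:split} and Lemma~\ref{lem:generate}, each orbit contains a split epimorphism with the fewest Klein blocks in which $A_1$ and $A_2$ generate $G$. Every other block can then be conjugated freely, and every other cyclic block can be given any generator.

There is at most one Klein block. For suppose that there are two. If one of them is not $A_1$ or $A_2$, we can conjugate it freely. If $A_1$ and $A_2$ are the only ones, we can put any element in the third block and conjugate $A_2$ by it. All involutions of $G$ are conjugate, so two Klein blocks can be made to share an involution. This contradicts minimality, by Lemma~\ref{lem:merge}(1).

\smallskip\noindent\textbf{Case 1: $\varepsilon=1$.} All blocks are cyclic, and we may take their generators to be $(a,b,1,\dots,1)$ with $\langle a,b\rangle=G$. Let $(a',b')$ be another generating pair. By \cite{BGK}, for any two nontrivial elements $a,a'$ of a nonabelian finite simple group, some $z$ generates the group with each of them. As in \cite{Gilman}, we then have the moves
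\[
(a,b,1)\longrightarrow(a,b,z)\longrightarrow(a,a',z)\longrightarrow(b',a',z)\longrightarrow(b',a',1)\longrightarrow(a',b',1).
\]
So there is exactly one orbit with $\varepsilon=1$.

\smallskip\noindent\textbf{Case 2: $\varepsilon=-1$.} There is exactly one Klein block $V$. This case occurs, since a Klein block may be added to two cyclic blocks generating $G$. We claim that, after moves, $V$ and one cyclic block generate $G$.

If $V$ is not $A_1$ or $A_2$, we may assume that $A_1=\langle a\rangle$ with $\tr a\neq0,\pm2$. Choose the trace $e$ of an element of order $(q+1)/2$ so that $e^2\neq4-(\tr a)^2$; there are at least two choices of $e^2$. By Macbeath \cite{Macbeath}, every triple in $\FF_q^3$ is the trace triple of a pair in $\SL_2(\FF_q)$. So there is an involution $s\in G$ with $\tr(as)=e$. The group $\langle a,s\rangle$ is irreducible, is not dihedral, and contains an element of order $(q+1)/2\geq9$. It is therefore $G$. Conjugating $V$ so that it contains $s$ proves the claim.

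The blocks may now be taken to be $(V,\langle a\rangle,1,\dots,1)$. If also $\langle V,a'\rangle=G$, we can put $a'$ in the third block and then make the second trivial. So the orbit depends only on the conjugacy class of $V$.

Write $V=\langle s,t\rangle$. The centralizer of $s$ in $G$ is a dihedral group $\langle z\rangle\rtimes\langle t\rangle$ with $s\in\langle z\rangle$. Every Klein subgroup of $G$ is conjugate to $\langle s,t\rangle$ or $\langle s,tz\rangle$. Put $\langle z\rangle$ in the third block, write it as the pair $(s,z)$, and apply Lemma~\ref{lem:merge}(2). The Klein block becomes a conjugate of $\langle s,tz\rangle$. The moves that return us to the form above only conjugate this block. Hence both classes give the same orbit, and there is exactly one orbit with $\varepsilon=-1$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:SL}]
The projection to $G$ of an epimorphism onto $\SL_2(\FF_q)$ has $\varepsilon=1$, so we may put it in the form of Case 1. The preimage of a cyclic subgroup of $G$ is cyclic, and any lift of a generating pair of $G$ generates $\SL_2(\FF_q)$. The moves of Case 1 therefore apply in $\SL_2(\FF_q)$ and give transitivity. In the normal form all the $\alpha_j$ have trivial image, so the epimorphism factors through the free fundamental group of a handlebody. Finally, $\SL_2(\ZZ)\to\SL_2(\FF_p)$ is surjective, which gives the lift.
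\end{proof}

\end{document}
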